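\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem*{nth}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

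\begin{document}

\title[Gravity water waves of large or infinite energy]{Global solutions of large or infinite energy for the gravity water waves equation in dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and scattering for the gravity water waves equation in dimension 3, with no assumption on the $L^2$ based norms of the data. The main requirements are that the linear solution be small in a Strichartz norm, and square integrable in time along slowly moving curves. The data can be arbitrarily large in the critical Sobolev space, and they need not belong to $L^2$. The key step is an energy estimate for the linearized equation, with a weight obtained by maximizing over slow curves.
\end{abstract}
\maketitle

\section{Introduction}

We study an incompressible, irrotational fluid of infinite depth, which moves under gravity and fills the region below the graph of $h(t,\cdot):\RR^2\to\RR$. Let $\psi$ be the trace of the velocity potential on the surface, and $G(h)\psi$ the normal velocity multiplied by $\sqrt{1+|\nabla h|^2}$. If gravity is normalized to $1$, the motion is governed by
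\[
\tag{WW}
\left\{
\begin{array}{l}
\p_t h=G(h)\psi,\\[2pt]
\p_t\psi=-h-\frac12|\nabla\psi|^2+\dfrac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)} .
\end{array}\right.
\]
We set $\Lambda=|D|$ and $u=h+i\Lambda^{1/2}\psi$. The data are $u(0)=u_0$, and the solution of the linear problem is
\[
\ell(t)=e^{-it\Lambda^{1/2}}u_0 .
\]

Germain, Masmoudi and Shatah \cite{GMS} proved that the solution is global and scatters if $u_0$ is small in $H^N$ and in $L^2(x^2dx)$, and if $t\|\ell(t)\|_{W^{4,\infty}}$ is small. Our aim is to keep only an averaged version of the last condition.

Waves of frequency $\mu$ travel at speed $\frac12\mu^{-1/2}$. Let $\Gamma_\mu$ be the set of curves $\gamma:[0,\infty)\to\RR^2$ which are slower in the long run, in the sense that
\[
|\gamma(t)-\gamma(s)|\le |t-s|^{2/3}+\tfrac1{10}\la\mu\ra^{-1/2}|t-s| .
\]
With $P_\mu$ the Littlewood--Paley projections, define
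\[
\|f\|_{\CM}=\sum_{\mu\in2^{\mathbb Z}}\la\mu\ra^{50}\sup_{\gamma\in\Gamma_\mu}\big\|(P_\mu f)(t,\gamma(t))\big\|_{L^2_t}.
\]
This norm is weaker than a Besov version of $L^2_tL^\infty_x$. Unlike the latter, it is finite for all smooth linear waves of finite energy: $\|\ell\|_\CM\lesssim\|u_0\|_{H^{52}}$.

\begin{nth}
There is an absolute integer $K$, and for each integer $N\ge4K$ a constant $C_N$, such that the following holds. Let $A\ge0$ and assume that
\begin{equation}\label{hyp}
\|\ell\|_{\CM}\le A,\qquad
\eps:=\|u_0\|_{W^{N+2K,4}}+\|\ell\|_{L^3([0,\infty);W^{N+2K,6})}\le e^{-C_N(1+A^2)} .
\end{equation}
Then {\rm(WW)} has a unique global solution with $u-\ell\in C([0,\infty);H^N)$, and
\[
\|u\|_{L^3([0,\infty);W^{N,6})}+\|u\|_{L^\infty([0,\infty);W^{N,6})}\lesssim\eps .
\]
\end{nth}

These solutions are asymptotically linear.

\begin{corollary}\label{scat}
Under \eqref{hyp}, there is $w_\infty$ with $\|w_\infty\|_{H^N}\lesssim\eps^2$ such that
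\[
u(t)-e^{-it\Lambda^{1/2}}(u_0+w_\infty)\longrightarrow0\quad\mbox{in $H^N+W^{N,3}$ as $t\to\infty$.}
\]
If moreover $u_0\in H^N$, then $u$ is bounded in $H^N$ and the convergence holds in $H^N$.
\end{corollary}

Two classes of data satisfy \eqref{hyp}. The first has large Sobolev norms.

\begin{corollary}\label{large}
Let $A\ge1$ and $\|u_0\|_{H^{N+2K+2}}\le A$. If $\|\ell\|_{L^3([0,\infty);L^6)}\le e^{-C'_NA^2}$, then the solution is global, bounded in $H^N$, and scatters in $H^N$.
\end{corollary}

This applies for instance to $n^{-1/2}\sum_{j=1}^n\chi(x-x_j)$, where $\chi$ is any Schwartz function, $n$ is large and the points $x_j$ are far apart. The $L^2$ based Sobolev and Besov norms of such data are close to those of $\chi$, hence as large as we please. The second class has infinite energy.

\begin{corollary}\label{random}
Let $2\le q<3$, $\widehat\chi\in C_c^\infty(\RR^2\setminus\{0\})$ and $c\in l^q(\mathbb Z^2)$. Let $g_j$ be independent symmetric random signs. With probability at least $1-C\exp(-C^{-1}\|c\|_{l^q}^{-2})$, the data
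\[
u_0=\sum_{j\in\mathbb Z^2}g_jc_j\chi(x-j)
\]
satisfy \eqref{hyp}, and so generate a global solution which scatters.
\end{corollary}

One may take $c_j$ to be a small multiple of $\la j\ra^{-\alpha}$ with $\frac23<\alpha\le1$. If $\widehat\chi$ does not vanish on some translate of $[-\pi,\pi]^2$, the data then belong to no $L^2$ based Sobolev or Besov space, homogeneous or not.

Let us comment on these statements. By Strichartz' estimate, \eqref{hyp} holds for all data which are small in $H^{N+2K+2}$, and in particular for the data of \cite{GMS} when their Sobolev index is large. We do not claim the pointwise rate $1/t$ of \cite{GMS}, which fails in our class already for $\ell$. We have not tried to make $K$ small. For data outside $L^2$, the operator $G(h)$ is given by the series \eqref{DN} below, which converges because the slope is small.

Two questions are left open. First, we do not know whether the exponential in \eqref{hyp} is optimal. Heuristically, the drift induced by the waves can compress short ripples by a factor $e^{cA^2}$, so we expect that it is. Second, the natural range in Corollary~\ref{random} is $q<4$, where $\|\ell(t)\|_\infty^2$ is still integrable. Our proof stops at $q=3$, where $\ell^3$ ceases to belong to $L^1_tL^2_x$.

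Local well-posedness in dimension 3 is due to Wu \cite{Wu99}; see also Lannes \cite{La} and Alazard, Burq and Zuily \cite{ABZ}. Global solutions for small localized data were constructed in \cite{GMS} and by Wu \cite{Wu11}. Zheng \cite{Zh} reduced the weight to $|x|^\alpha$ for any $\alpha>0$, and proved almost global existence without weights.

The strongest previous result is the recent theorem of Ifrim, Pineau and Tataru \cite{IPT}. It gives global well-posedness in $H^s\times H^{s+1/2}$, $s\ge2+\frac1{12}$, for data which are small in the critical space $\dot B^2_{2,1}\times\dot B^{5/2}_{2,1}$. We need much more regularity, so our theorem does not contain theirs. It goes beyond it in three respects. The critical norm may be arbitrarily large (Corollary~\ref{large}) or infinite (Corollary~\ref{random}), and neither case can be reached by rescaling. We also obtain scattering without localization, which in \cite{IPT} is only stated as an expectation for more regular data.

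In dimension 2, Wang \cite{Wa} constructed global solutions whose energy is infinite because of low frequencies. Deng, Ionescu and Pusateri \cite{DIP1,DIP2} studied, on long finite time intervals, solutions of large energy and small amplitude. Randomization in physical space was used for the Schr\"odinger equation by Murphy \cite{Mu}, and we estimate the random linear wave by the method of Burq and Tzvetkov \cite{BT}.

\subsection*{Slow curves}
After a normal form transform \cite{Sh,GMS} the nonlinearity is cubic, and $L^3L^6$ is the norm which puts a cubic term in $L^1L^2$. The difficulty is the loss of derivatives. It is usually overcome by an energy inequality $E'\lesssim\|u\|_{W^{k,\infty}}^2E$. Here $E$ may be infinite, and so may the integral of $\|u\|^2_{W^{k,\infty}}$.

To deal with the first problem, we fix a large frequency $\lambda$ and subtract from $u$ the linear wave and some quadratic terms. What remains has finite energy. It solves the equation linearized at the part of $u$ of frequency below $\lambda^{1/10}$, up to errors which are smoother than $u$.

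To deal with the second, we observe that a short wave moves slowly. Its energy therefore grows according to the integral of $|u|^2$ along a slow curve. We take the largest such integral among the curves ending at $(t,x)$, and put its exponential in the energy as a weight.

The weight is a variant of Alinhac's ghost weight \cite{Al}. The cubic correction of the energy follows the modified energy method \cite{AD,HIT,IP,Zh}. The difference of speed between long and short waves is also exploited in \cite{IPT}, through interaction Morawetz estimates; we use no result of that paper.

\subsection*{Plan of the article}
\emph{Section~\ref{sec:nf}} contains the normal form transform and the statement of the a priori estimate. The weighted energy estimate is proved in \emph{Section~\ref{sec:energy}}, and the a priori estimate in \emph{Section~\ref{sec:apriori}}. The theorem is deduced in \emph{Section~\ref{sec:exist}}, and the corollaries in \emph{Sections~\ref{sec:scat}} and \emph{\ref{sec:data}}. The tools are gathered at the end: linear estimates in \emph{appendix~\ref{ap:lin}}, the Dirichlet--Neumann operator and multilinear estimates in \emph{appendix~\ref{ap:multi}}, and an elementary operator calculus in \emph{appendix~\ref{ap:calc}}.

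\subsection*{Notation}
Fix a smooth radial $\varphi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We write $P_{\le\mu}=\varphi(D/\mu)$, $P_{>\mu}=1-P_{\le\mu}$ and $P_\mu=P_{\le\mu}-P_{\le\mu/2}$. Sums over $\mu,\kappa,\lambda$ are dyadic. On a time interval $[0,T]$,
\[
X^s=L^3_tW^{s,6}_x\cap L^\infty_tW^{s,6}_x,\qquad \CL=\p_t+i\Lambda^{1/2}.
\]
The letter $\sigma$ denotes a loss of derivatives. It is an absolute integer, independent of $K$ and $N$, which increases finitely many times in the course of the proof. We take for $K$ a multiple of $20$ exceeding $100$ times its final value.

Implicit constants may depend on $N$, but not on $T$, $A$, the frequencies, or the size of the solution. Finally, $\Theta$ stands for any quantity $e^{C(1+A^2)}$ with $C$ depending only on $N$.

\section{Normal form transform}\label{sec:nf}

We write (WW) as $\CL u=\CN(u)$. By appendix~\ref{ap:multi}, $\CN$ is an \emph{expansion}: a convergent series of multilinear terms, which can be estimated like products by Lemma~\ref{multi}. Its quadratic part is (see \cite[Section 3]{GMS})
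\[
Q(u,u)=-\nabla\cdot(h\nabla\psi)-\Lambda(h\Lambda\psi)+\tfrac i2\Lambda^{1/2}\big((\Lambda\psi)^2-|\nabla\psi|^2\big),
\]
where $Q$ is symmetric and bilinear over $\RR$.

\begin{lemma}\label{nf}
There is a symmetric bilinear expansion $\CB$ such that
\begin{equation}\label{LB}
\CL\CB(f,g)=Q(f,g)+\CB(\CL f,g)+\CB(f,\CL g).
\end{equation}
It satisfies $\|\CB(f,g)\|_r\lesssim\|f\|_{W^{2,p}}\|g\|_{W^{2,q}}$ if $\frac1r=\frac1p+\frac1q$ and $1<p,q,r<\infty$.
\end{lemma}

\begin{proof}
Let $\xi=\xi_1+\xi_2$. As an operator acting on $u$ and $\bar u$, $Q$ has symbols which are multiples of
\[
\frac{\xi\cdot\xi_2-|\xi||\xi_2|}{|\xi_2|^{1/2}}\qquad\mbox{and}\qquad
|\xi|^{1/2}\,\frac{\xi_1\cdot\xi_2+|\xi_1||\xi_2|}{|\xi_1|^{1/2}|\xi_2|^{1/2}} .
\]
Dividing them by $i\Phi$, where $\Phi=|\xi|^{1/2}\pm|\xi_1|^{1/2}\pm|\xi_2|^{1/2}$ is the corresponding phase, gives symbols $b$ for which \eqref{LB} holds.

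Localize smoothly to a region where two of the frequencies $\xi,\xi_1,\xi_2$ have size $\lambda$ and the third, $\alpha$, satisfies $|\alpha|\lesssim\lambda$. Let $\beta$ be one of $\xi_1,\xi_2$, distinct from $\alpha$. The symbols of $Q$ are $O(\lambda|\alpha|^{1/2})$; when $\alpha=\xi_1$ we use that $\xi\cdot\xi_2-|\xi||\xi_2|$ vanishes at $\xi_1=0$. Strict subadditivity of the square root gives $|\Phi|\gtrsim|\alpha|^{1/2}$. In these bounds for the symbols and for $1/\Phi$, an $\alpha$ derivative costs $|\alpha|^{-1}$ and a $\beta$ derivative costs $\lambda^{-1}$. Hence
\[
|\p_\alpha^j\p_\beta^kb|\lesssim\lambda\,|\alpha|^{-|j|}\lambda^{-|k|}.
\]
A Fourier series in $\beta$ writes the localized symbol as
\[
\lambda\sum_{n\in\mathbb Z^2}b_n(\alpha)\,e^{in\cdot\beta/C\lambda}\,\widetilde\varphi(\beta/\lambda).
\]
Here $\widetilde\varphi$ is a cutoff, and the $b_n$ are Mikhlin multipliers whose norms decay rapidly in $n$. The operator $\lambda\widetilde\varphi(D/\lambda)(1-\Delta)^{-1}$ has a kernel of $L^1$ norm $O(\lambda\la\lambda\ra^{-2})$, which is summable in $\lambda$. Both assertions follow.
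\end{proof}

Define $w$ by
\begin{equation}\label{defw}
u=\ell+w+\CB(u,u).
\end{equation}
By \eqref{LB},
\begin{equation}\label{eqw}
\CL w=\CC(u):=\CN(u)-Q(u,u)-2\CB(u,\CN(u)),\qquad w(0)=-\CB(u_0,u_0),
\end{equation}
and $\CC$ only has terms of degree at least $3$.

The a priori estimate is stated for solutions of finite energy, but it does not involve their energy.

\begin{proposition}\label{apriori}
Let $u\in C([0,T];H^{N+1})$ be a solution with $u_0\in H^\infty$. Assume that, on $[0,T]$,
\[
\|\ell\|_\CM\le A,\qquad\|u_0\|_{W^{N+K,4}}+\|\ell\|_{X^{N+K}}\le\eps\le\delta,\qquad\|u\|_{X^N}\le\delta,
\]
where $\delta$ is small depending only on $N$. Then $\|u\|_{X^{N+K/20}}\lesssim\eps+\Theta\delta^2$.
\end{proposition}

These assumptions are in force until the end of Section~\ref{sec:apriori}. Lemmas~\ref{nf} and~\ref{multi} give
\begin{equation}\label{first}
\|w(0)\|_{H^{N+K-\sigma}}\lesssim\eps^2,\qquad\|\CC(u)\|_{L^1H^{N-\sigma}}\lesssim\delta^3,\qquad
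\|\CB(u,u)\|_{(L^{3/2}\cap L^\infty)W^{N-\sigma,3}}\lesssim\delta^2 .
\end{equation}
We apply Lemma~\ref{linear} to $w$. By Bernstein's inequality, the $L^2W^{51,3}$ norm controls the $\CM$ norm, which takes care of $\CB(u,u)$. Therefore
\begin{equation}\label{second}
\|w\|_{X^{N-\sigma}}+\|u-\ell\|_{X^{N-\sigma}}\lesssim\delta^2,\qquad\|u\|_\CM\lesssim1+A .
\end{equation}
It remains to recover the derivatives which were lost.

\section{Energy estimates}\label{sec:energy}

Let $\lambda_0=e^{C(1+A^2)}$ with $C$ large. Fix a dyadic $\lambda\ge\lambda_0$, and set
\[
\nu=\lambda^{1/10},\qquad v=P_{\le\nu}u=h_v+i\Lambda^{1/2}\psi_v,\qquad u^\sharp=u-v .
\]

\begin{proposition}\label{energy}
Let $U\in C^1([0,T];H^{N-\sigma})$ have Fourier support in $\{|\xi|\ge\frac12\sqrt\lambda\}$ and solve
\begin{equation}\label{linU}
\CL U-D\CN(v)U=f .
\end{equation}
Assume that
\begin{equation}\label{assU}
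\|U\|_{X^{N-\sigma}}+\|f\|_{L^1H^{N-\sigma}}\lesssim\delta^2,\qquad
\|U(0)\|_{H^{N-\sigma}}+\|P_{>8\sqrt\lambda}f\|_{L^1H^{N-\sigma}}\lesssim\nu^{-K}\delta^2 .
\end{equation}
Then $\|P_\lambda U\|_{L^\infty L^2}\lesssim\Theta\delta^2\lambda^{-N+\sigma}\nu^{-K}$.
\end{proposition}

The proof occupies the rest of this section.

\subsection*{The linearized equation}
By \eqref{DN}, $G(h_v)=\Lambda^{1/2}\CG\Lambda^{1/2}$ with $\CG$ symmetric. Set
\[
B=\frac{G(h_v)\psi_v+\nabla h_v\cdot\nabla\psi_v}{1+|\nabla h_v|^2},\qquad V=\nabla\psi_v-B\nabla h_v,\qquad a=1+\p_tB+V\cdot\nabla B .
\]
The derivative of $G(h)\psi$ at $(h_v,\psi_v)$ in the direction $(h',\psi')$ is \cite{La}
\[
G'=G(h_v)(\psi'-Bh')-\nabla\cdot(Vh').
\]
Consequently, the derivative of the nonlinear terms in the equation for $\psi$ is $-V\cdot\nabla\psi'+BG'+BV\cdot\nabla h'$. Introduce the good unknown and its source term,
\[
Y=\big(\Re U,\ \Im U-\Lambda^{1/2}(B\Re U)\big),\qquad g=\big(\Re f,\ \Im f-\Lambda^{1/2}(B\Re f)\big).
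\]
Then \eqref{linU} becomes
\begin{equation}\label{eqY}
\p_tY=\CA Y+g,\qquad\CA=\Lambda^{1/2}J\sH-\CV+R,
\end{equation}
where $\CV=V\cdot\nabla$ and
\[
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\sH=\begin{pmatrix}a&0\\0&\CG\end{pmatrix},\qquad
R=-\begin{pmatrix}\nabla\cdot V&0\\0&[\Lambda^{1/2},\CV]\Lambda^{-1/2}\end{pmatrix}.
\]
This computation does not require $v$ to be a solution.

We now truncate the coefficients. In $B,V,a$ we discard the terms of degree greater than $\nu$ in $(v,\p_tv)$, and in the series \eqref{DN} for $\CG$ the terms with $n\ge\nu$. We keep the same names, and define $Y$ with the truncated $B$. By Lemma~\ref{multi}, this changes $g$ by $O(2^{-\nu}\delta^2)$ in $L^1H^{N-\sigma}$. From now on, $\CA$ and multiplication by $B$ move frequencies by at most $C\nu^2\ll\sqrt\lambda$. In particular, $Y$ has Fourier support in $\{|\xi|\ge\frac14\sqrt\lambda\}$.

We will use the norm
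\[
\|Y\|_*^2=\sum_\kappa\omega_\kappa^2\|P_\kappa Y\|_2^2,\qquad\omega_\kappa=\min(1,\kappa/\lambda)^{3N}.
\]
It is bounded by $\lambda^{-s}\|Y\|_{H^s}$ for $0\le s\le3N$, and by $\lambda^{-3N/2}\|Y\|_2$ for functions of frequency $O(\sqrt\lambda)$. Since $N\ge4K$, \eqref{assU} implies
\begin{equation}\label{dataY}
\|Y(0)\|_*+\int_0^T\|g\|_*\,dt\lesssim\delta^2\lambda^{-N+\sigma}\nu^{-K},\qquad
\sum_\kappa\omega_\kappa\|P_\kappa Y\|_{L^3L^6}\lesssim\delta^2\lambda^{-N+\sigma}.
\end{equation}

\subsection*{Local size of the coefficients}
Let $b$ be one of the functions $V$, $a-1$, $\p_ta$, $\nabla h_v$, $\p_t\nabla h_v$. Replacing $\p_tv$ by $-i\Lambda^{1/2}v+P_{\le\nu}\CN(u)$, and similarly for $\p_t^2v$, we view $b$ as an expansion in $u$. Its linear part $b^\lin$ is, respectively,
\[
\nabla\psi_v,\qquad-\Lambda h_v,\qquad-\Lambda^2\psi_v,\qquad\nabla h_v,\qquad\nabla\Lambda\psi_v .
\]
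Each of these is obtained from $v,\bar v$ by homogeneous multipliers of degree between $\frac12$ and $\frac32$.

Let $\rho_\mu(x)=\mu_-^2\la\mu_-x\ra^{-3}$, where $\mu_-=\min(\mu,1)$. We define two majorants of a function $f$,
\begin{equation}\label{major}
f^\natural=\sum_\mu\la\mu\ra^{20}\rho_\mu*|P_\mu f|,\qquad f^\flat=\sum_{|\alpha|\le20}\rho_1*|\p^\alpha f| .
\end{equation}
Both change by at most a factor $C\la y\ra^3$ under translation by $y$. Both dominate $|\p^\alpha f|$ for $|\alpha|\le10$. Set
\[
F=(v^\natural)^2+(\CL v)^\natural+\sum_b(b-b^\lin)^\flat .
\]
By Lemma~\ref{multi} and Bernstein's inequality,
\begin{equation}\label{Ftemp}
F\lesssim\delta^2,\qquad F(t,x-y)\lesssim\la y\ra^6F(t,x).
\end{equation}

\begin{lemma}\label{split}
We have $F\le F_1+F_2$, where $F_1$ is continuous, satisfies \eqref{Ftemp} and $|\nabla F_1|\lesssim F_1$, and
\[
\sup_{\gamma\in\Gamma_{4\nu}}\int_0^TF_1(t,\gamma(t))\,dt\lesssim1+A^2,\qquad\|F_2\|_{L^{3/2}L^3}\lesssim\nu^{-K}\delta^2 .
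\]
\end{lemma}

\begin{proof}
Write $\|f\|_{[p]}=\sup_{\gamma\in\Gamma_{4\nu}}\|f(t,\gamma(t))\|_{L^p_t}$. These norms obey H\"older's inequality. They are invariant under translations in $x$, so convolution with an integrable kernel is bounded on them. Since $\Gamma_{4\nu}\subset\Gamma_\mu$ for $\mu\le4\nu$, \eqref{second} gives
\begin{equation}\label{vM}
\sum_\mu\la\mu\ra^{50}\|P_\mu v\|_{[2]}\lesssim1+A .
\end{equation}
Thus $(v^\natural)^2$ can be put in $F_1$. So can the majorants of the terms of degree at least $3$ in $\CL v$ and $b$, which are $O(\delta^3)$ in $L^1L^\infty$.

It remains to consider quadratic terms. By the formulas for $Q$, $B$, $V$ and $a$, they are finite sums of expressions
\[
m_0(D)\big[m_1(D)u^\pm\cdot m_2(D)u^\pm\big],\qquad u^+=u,\quad u^-=\bar u .
\]
Up to factors $\varphi(\xi/\nu)$, each $m_j$ is homogeneous of degree between $0$ and $3$, and smooth away from the origin. Moreover $m_0$ either equals $1$ or has positive degree, and for $\CL v$ it has positive degree. In the latter case, the kernels of the operators $P_\mu m_0(D)$ have $L^1$ norms which are summable over $\mu\le1$.

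Insert $u=v+u^\sharp$. By \eqref{vM}, the majorants of the terms with two arguments $v$ have $[1]$ norm $O(1+A^2)$; we put them in $F_1$. The majorants of the other terms form $F_2$. Their $L^{3/2}L^3$ norm is at most $C\delta\|u^\sharp\|_{X^\sigma}\lesssim\nu^{-K}\delta^2$. The pointwise properties of $F_1$ follow from those of the kernels $\rho_\mu$.
\end{proof}

\subsection*{The weight}
Let $L$ be a large constant, depending only on $N$, to be fixed below. The smallness of $\delta$ and the constant in $\lambda_0$ will depend on $L$. Set
\[
c(t)=L\big(\lambda^{-1/4}+\|V(t)\|_\infty\big).
\]
Since $\|V\|_{L^3L^\infty}\lesssim\delta$ and $\lambda^{-1/4}\ll\nu^{-1/2}$, H\"older's inequality shows that every curve with $|\gamma'|\le c$ belongs to $\Gamma_{4\nu}$.

\begin{lemma}\label{weight}
There is a function $m(t,x)$, Lipschitz in $t$ and with Fourier support in $\{|\xi|\le\nu\}$, such that $\Theta^{-1}\le m\le1$ and
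\begin{equation}\label{ghost}
\dd:=-\p_tm\ \ge\ LmF_1+c(t)|\nabla m| .
\end{equation}
Moreover, with constants independent of $L$,
\begin{equation}\label{mtemp}
m(x-y)\lesssim\la\nu y\ra\,m(x),\qquad\dd(x-y)\lesssim\la\nu y\ra^4\dd(x),\qquad|\nabla m|\lesssim\nu m,\qquad|\nabla\dd|\lesssim\nu\dd .
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
q(t,x)=\sup\Big\{\int_0^tF_1(s,\gamma(s))\,ds\ :\ |\gamma'|\le c,\ \gamma(t)=x\Big\}.
\]
By Lemma~\ref{split}, $0\le q\lesssim1+A^2$. Translating curves shows that $q$ is Lipschitz in $x$. Shortening or extending them then shows that it is Lipschitz in $t$; the Lipschitz constants play no role.

Extend an almost optimal curve beyond time $t$, with velocity $c\,e$ for a unit vector $e$. At each point where $q$ is differentiable, this gives $\p_tq+c\,e\cdot\nabla q\ge F_1$. Therefore
\[
\p_tq\ge F_1+c|\nabla q|\quad\mbox{almost everywhere.}
\]
Let $q_1=\rho_1*q$. Since $\rho_1*F_1\gtrsim F_1$, there is a constant $C_1$ such that
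\[
\p_tq_1\ge C_1^{-1}F_1+c|\nabla q_1| .
\]
Also $q_1+|\nabla q_1|\lesssim1+A^2$. As $\p_tq\ge0$, we have $\p_tq_1(x-y)\lesssim\la y\ra^3\p_tq_1(x)$.

Put $m_0=e^{-C_2Lq_1}$, with $C_2$ a large constant. Then
\[
\frac{m_0(x-y)}{m_0(x)}\le\exp\big(CC_2L(1+A^2)\min(|y|,1)\big)\le3\la\nu y\ra .
\]
Indeed, the exponent exceeds $1$ only if $|y|\ge(CC_2L(1+A^2))^{-1}$. For such $y$, $\nu|y|$ exceeds $e^{CC_2L(1+A^2)}$ by the choice of $\lambda_0$. Thus $m_0$ and $-\p_tm_0=C_2Lm_0\p_tq_1$ satisfy the first two bounds in \eqref{mtemp}, with constants independent of $C_2$ and $L$. Moreover
\[
-\p_tm_0\ge C_2C_1^{-1}Lm_0F_1+c|\nabla m_0| .
\]

Finally, take a Schwartz function $\varrho\ge0$ of integral $1$, with $\widehat\varrho$ supported in the unit ball, and let $m=\nu^2\varrho(\nu\,\cdot)*m_0$. This convolution changes each of $m_0$, $-\p_tm_0$ and $m_0F_1$ only by a factor bounded above and below. This gives \eqref{mtemp}, and also \eqref{ghost} if $C_2$ is large enough.
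\end{proof}

\subsection*{Removing the cubic terms from the energy}
Fix a dyadic $\kappa\ge\frac1{100}\sqrt\lambda$. In this subsection, each multiplier occurring in $\CA$ (namely $\Lambda^{\pm1/2}$, $\nabla$, and the operators $E,\Pi$ in \eqref{DN}) is multiplied by a smooth radial cutoff to $|\xi|\sim\kappa$. The cutoff equals $1$ for $\kappa/8\le|\xi|\le8\kappa$. We write $\varpi$ for the localized $\Lambda^{1/2}$.

We use the classes $\CO_0,\CO_1,\CO_2$ of appendix~\ref{ap:calc}, associated with $\kappa$ and $F(t,\cdot)$. An element of $\CO_n$ is an operator of order zero whose local size is $F^{n/2}$. By the definition of $F$, multiplication by $b$ is in $\CO_1$, and multiplication by $b-b^\lin$ is in $\CO_2$. With $\sH'=\sH-I$, Lemma~\ref{calc} gives
\begin{equation}\label{classes}
\varpi\in\kappa^{1/2}\CO_0,\qquad\CV\in\kappa\,\CO_1,\qquad\sH',\ \p_t\sH',\ R,\ \CV+\CV^*\in\CO_1 .
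\end{equation}
Each operator which is placed here in $\CO_1$, as well as $\kappa^{-1}\CV$, differs from its linear part by an element of $\CO_2$. For the series defining $\CG$ and $\p_t\CG$, we place the first two factors $M$ or $\p_tM$ of each term in $\CO_1$. The others are placed in $\delta\CO_0$, and the series is summed in the algebra $\CO_0$.

\begin{lemma}\label{sym}
There is a $2\times2$ matrix of operators $S(t)$ such that
\[
S-P_\kappa^2\in\CO_1,\qquad\p_tS+S\CA+\CA^*S\in\CO_2 .
\]
The ranges of $S$ and $S^*$ consist of functions with Fourier support in $\{\kappa/4\le|\xi|\le4\kappa\}$.
\end{lemma}

\begin{proof}
Let $R'=R^*-\CV-\CV^*\in\CO_1$. Since $\sH$ is symmetric,
\[
S\CA+\CA^*S=\Psi(S)+[\CV,S]+SR+R'S,\qquad\Psi(S):=S\varpi J\sH-\sH J\varpi S .
\]
Let $\Psi_0(S)=S\varpi J-J\varpi S$ be the same expression with $\sH$ replaced by $I$. For a scalar operator $s$, direct computation gives
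\begin{equation}\label{cancel}
\Psi(s\sH)=[s,\sH\varpi]J\sH,\qquad\Psi(sJ)=[\sH,\varpi]s+[\varpi\sH,s].
\end{equation}
The commutators in these identities are what prevents a loss of half a derivative.

\medskip\noindent\emph{Step 1: the leading term.}
Let $S_0=P_\kappa^2\sH$. By \eqref{classes}, \eqref{cancel} and Lemma~\ref{calc},
\[
\p_tS_0+S_0\CA+\CA^*S_0=Z\mod\CO_2,
\]
where $Z$ is the linear part of
\[
P_\kappa^2\p_t\sH'+[P_\kappa^2,\sH']\varpi J+[\CV,P_\kappa^2]+P_\kappa^2R+R'P_\kappa^2 .
\]
In the notation of Lemma~\ref{calc}(iii), $Z=\sum_\pm\operatorname{Op}(l_\pm,v^\pm)$. The symbols $l_\pm(\xi,\eta)$ are sums of products of three factors: the symbol of some $b^\lin$, at most one component of $\eta$ coming from a commutator or a divergence, and a smooth function of $(\xi/\kappa,\eta/\kappa)$. We can take them supported in $|\eta|\le4\nu$, with $\xi$ within $4\nu$ of the support of $P_\kappa$. Hence
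\[
|\p_\xi^\alpha\p_\eta^\beta l_\pm|\lesssim|\eta|^{1/2}\la\eta\ra^2\kappa^{-|\alpha|}|\eta|^{-|\beta|}.
\]

\noindent\emph{Step 2: division by the phase.}
Split $l_\pm=l_\pm^c+l_\pm^a$ into matrices which commute and anticommute with $J$. Define
\begin{gather*}
s_\pm^{\,\bullet}=-l_\pm^{\,\bullet}\big(\mp i|\eta|^{1/2}+\Delta^\bullet J\big)^{-1},\qquad\bullet\in\{c,a\},\\
\Delta^c=|\xi|^{1/2}-|\xi+\eta|^{1/2},\qquad\Delta^a=|\xi|^{1/2}+|\xi+\eta|^{1/2}.
\end{gather*}
The inverse equals $(\mp i|\eta|^{1/2}-\Delta^\bullet J)/((\Delta^\bullet)^2-|\eta|)$. Now $(\Delta^c)^2\lesssim|\eta|^2/\kappa\ll|\eta|$, while $(\Delta^a)^2\sim\kappa\gg|\eta|$. It follows that $s^c_\pm$ and $\kappa^{1/2}s^a_\pm$ satisfy the assumption of Lemma~\ref{calc}(iii).

A matrix which commutes with $J$ is a combination of $I$ and $J$. Therefore
\[
S_1:=\sum_\pm\operatorname{Op}(s^c_\pm+s^a_\pm,v^\pm)=s_1I+s_2J+S^a,
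\]
where $s_1,s_2\in\CO_1$ are scalar and $S^a\in\kappa^{-1/2}\CO_1$. The operator $\Psi_0$ acts on the symbols $s_\pm^{\,\bullet}$ as right multiplication by $\Delta^\bullet J$. Also $\p_tv^\pm=\mp i\Lambda^{1/2}v^\pm+(\CL v)^\pm$, and $(\CL v)^\natural\le F$. Thus
\begin{equation}\label{homol}
\p_tS_1+\Psi_0(S_1)=-Z\mod\CO_2,\qquad\p_ts_1\in\CO_1 .
\end{equation}

\noindent\emph{Step 3: the remaining terms.}
Let $\widetilde S_1=s_1\sH+s_2J+S^a$ and $S=S_0+\widetilde S_1$. By \eqref{classes} and Lemma~\ref{calc}, the operators
\[
\p_t(\widetilde S_1-S_1)=\p_t(s_1\sH'),\qquad[\CV,\widetilde S_1],\qquad\widetilde S_1R,\qquad R'\widetilde S_1
\]
belong to $\CO_2$. By \eqref{cancel},
\begin{align*}
\Psi(\widetilde S_1)-\Psi_0(S_1)={}&[s_1,\varpi]J\sH'+[s_1,\sH'\varpi]J\sH+[\sH',\varpi]s_2+[\varpi\sH',s_2]\\
&+S^a\varpi J\sH'-\sH'J\varpi S^a .
\end{align*}
The terms on the first line are in $\kappa^{-1/2}\CO_2$, and those on the second are in $\CO_2$. Together with Step 1 and \eqref{homol}, this proves the lemma. The support property holds because $\nu^2\ll\kappa$.
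\end{proof}

\subsection*{The energy inequality}
For each $\kappa$ as above, set
\[
\mathcal E_\kappa=\Re\la mSY,Y\ra,\qquad Y_\kappa=\sum_{\kappa/16\le\kappa'\le16\kappa}P_{\kappa'}Y,
\]
and define $g_\kappa$ like $Y_\kappa$. Both $m$ and $\CA$ move frequencies by $O(\nu^2)$. So in $\mathcal E_\kappa$ and in its time derivative we may replace $Y$ by $Y_\kappa$, $g$ by $g_\kappa$, and $\CA$ by its localized version. Then \eqref{eqY} gives
\begin{align*}
\frac{d}{dt}\mathcal E_\kappa=\Re\Big[&-\la\dd SY_\kappa,Y_\kappa\ra+\la m(\p_tS+S\CA+\CA^*S)Y_\kappa,Y_\kappa\ra\\
&+\la[\CA^*,m]SY_\kappa,Y_\kappa\ra+\la mSg_\kappa,Y_\kappa\ra+\la mSY_\kappa,g_\kappa\ra\Big].
\end{align*}
We estimate these terms by Lemma~\ref{calc}(iv).

\smallskip\noindent$\bullet$ We have $S-P_\kappa^2\in\delta\CO_0$. By \eqref{mtemp}, the commutator $[\dd,P_\kappa]$ has local size $\nu\kappa^{-1}\dd$. Hence the first term equals
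\[
-\int\dd\,|P_\kappa Y|^2+O(\delta+\nu/\kappa)\int\dd\,|Y_\kappa|^2 .
\]
For the same reasons, $\mathcal E_\kappa=\int m|P_\kappa Y|^2+O(\delta+\nu/\kappa)\int m|Y_\kappa|^2$.

\smallskip\noindent$\bullet$ By Lemmas~\ref{sym} and~\ref{split} and by \eqref{ghost}, the second term is bounded by a multiple of
\[
\int mF|Y_\kappa|^2\lesssim\frac1L\int\dd\,|Y_\kappa|^2+\|F_2\|_3\|Y_\kappa\|_6\|Y_\kappa\|_2 .
\]

\noindent$\bullet$ The kernel of $\CA^*$ is concentrated at scale $1/\kappa$ and has size $\kappa^{1/2}+\kappa\|V\|_\infty$. By \eqref{ghost} and \eqref{mtemp},
\[
|m(x)-m(x-y)|\lesssim\kappa^{-1}\la\kappa y\ra^5\,\dd(x)/c(t).
\]
Since $\kappa^{-1/2}+\|V\|_\infty\lesssim c(t)/L$, the third term is $O(L^{-1})\int\dd\,|Y_\kappa|^2$.

\smallskip
Altogether,
\[
\frac{d}{dt}\mathcal E_\kappa+\int\dd\,|P_\kappa Y|^2\lesssim\Big(\delta+\frac\nu\kappa+\frac1L\Big)\int\dd\,|Y_\kappa|^2+\|Y_\kappa\|_2\big(\|F_2\|_3\|Y_\kappa\|_6+\|g_\kappa\|_2\big).
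\]
Multiply by $\omega_\kappa^2$ and sum over $\kappa\ge\frac1{100}\sqrt\lambda$. This range contains all the frequencies of $Y$, and neighboring weights $\omega_\kappa$ are comparable. Choose $L$ large, then $\delta$ small and $\lambda_0$ large. The first term on the right is then absorbed by the left side, and
\[
\Theta^{-1}\|Y\|_*^2\lesssim\sum_\kappa\omega_\kappa^2\mathcal E_\kappa\lesssim\|Y\|_*^2 .
\]
Integrating in time gives
\[
\sup_t\|Y\|_*\lesssim\Theta\Big(\|Y(0)\|_*+\int_0^T\|g\|_*\,dt+\|F_2\|_{L^{3/2}L^3}\sum_\kappa\omega_\kappa\|P_\kappa Y\|_{L^3L^6}\Big).
\]
By \eqref{dataY} and Lemma~\ref{split}, the right side is $O(\Theta\delta^2\lambda^{-N+\sigma}\nu^{-K})$. Since $\|P_\lambda U\|_2\lesssim\lambda^{1/2}\|Y\|_*$, Proposition~\ref{energy} is proved. \qed

\section{Proof of the a priori estimate}\label{sec:apriori}

We keep the notation $\lambda,\nu,v,u^\sharp$, and write $\ell^\sharp=P_{>\nu}\ell$ and $P^+=P_{>\sqrt\lambda}$. Our assumptions give
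\begin{equation}\label{gain}
\|u^\sharp\|_{X^{N/2+\sigma}}+\|\ell^\sharp\|_{X^N}\lesssim\nu^{-K}\delta,\qquad
\|\CL u^\sharp\|_{L^{3/2}W^{N/2+\sigma,3}}\lesssim\nu^{-K}\delta^2,
\end{equation}
where we used that $\CL u^\sharp=P_{>\nu}\CN(u)$.

\subsection*{Choice of the unknown}
We undo the part of the normal form transform which loses derivatives, by setting
\[
U=P^+w+2\CB\big(v,P^+(u-\ell)\big).
\]
Let us check the assumptions of Proposition~\ref{energy}. The support condition is clear, and $\|U\|_{X^{N-\sigma}}\lesssim\delta^2$ by \eqref{second}. Since $U(0)=P^+w(0)$, \eqref{first} gives $\|U(0)\|_{H^{N-\sigma}}\lesssim\nu^{-K}\delta^2$.

By \eqref{LB} and \eqref{eqw}, the function $f=\CL U-D\CN(v)U$ equals
\begin{align*}
f={}&P^+\CC(u)+2\CB\big(\CL v,P^+(u-\ell)\big)+2\CB\big(v,P^+\CN(u)\big)\\
&+2Q\big(v,P^+(u-\ell)-U\big)-\big[D\CN(v)U-2Q(v,U)\big].
\end{align*}
The difference $P^+(u-\ell)-U=P^+\CB(u,u)-2\CB(v,P^+(u-\ell))$ is quadratic. So all terms in $f$ have degree at least $3$ in $(u,\ell,U)$, and Lemma~\ref{multi} gives $\|f\|_{L^1H^{N-\sigma}}\lesssim\delta^3$.

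\subsection*{Bound for the high frequencies of $f$}
Insert \eqref{defw} and $u=v+u^\sharp$ in the definition of $U$. We find that $U$ differs from
\[
U_0=u^\sharp-\ell^\sharp-\CB(u^\sharp,u^\sharp)-2\CB(v,\ell^\sharp)
\]
by a function of frequency at most $3\sqrt\lambda$. By \eqref{LB},
\begin{subequations}
\begin{align}
\CL U_0-D\CN(v)U_0={}&\big[\CN(u)-\CN(v)-D\CN(v)u^\sharp-Q(u^\sharp,u^\sharp)\big]+D\CN(v)\CB(u^\sharp,u^\sharp)\label{t1}\\
&-2\CB(\CL u^\sharp,u^\sharp)\label{t2}\\
&+\big[D\CN(v)\ell^\sharp-2Q(v,\ell^\sharp)\big]+2D\CN(v)\CB(v,\ell^\sharp)-2\CB(\CL v,\ell^\sharp)\label{t3}\\
&+\CN(v)-\CL v .\label{t4}
\end{align}
\end{subequations}
We bound these terms in $L^1H^{N-\sigma}$.

\smallskip\noindent$\bullet$ Each monomial in \eqref{t1} has degree at least $3$ and has two arguments equal to $u^\sharp$. In Lemma~\ref{multi}, one of these two is measured in $X^{N/2+\sigma}$. By \eqref{gain}, we get $O(\nu^{-K}\delta^3)$.

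\smallskip\noindent$\bullet$ For \eqref{t2}, use Leibniz' rule and the bound of Lemma~\ref{nf} with $(p,q,r)=(3,6,2)$. One of the two arguments carries at most $N/2$ derivatives, so \eqref{gain} gives $O(\nu^{-K}\delta^3)$ again.

\smallskip\noindent$\bullet$ Each monomial in \eqref{t3} has degree at least $3$ and contains $\ell^\sharp$. The same bound follows.

\smallskip\noindent$\bullet$ In \eqref{t4}, and in $(\CL-D\CN(v))(U-U_0)$, only the terms of degree at least $\nu$ in $v$ can reach frequencies above $8\sqrt\lambda$. They contribute $O(2^{-\nu}\delta^3)$ to $P_{>8\sqrt\lambda}f$.

\smallskip
Thus \eqref{assU} holds, and Proposition~\ref{energy} applies.

\subsection*{Recovering the derivatives}
For $\lambda\ge\lambda_0$,
\[
P_\lambda u=P_\lambda U+P_\lambda\ell+P_\lambda\big[\CB(u^\sharp,u^\sharp)+2\CB(v,\ell^\sharp)\big].
\]
By \eqref{gain}, the bracket is $O(\nu^{-K}\delta^2)$ in $X^{N-\sigma}$. For the frequencies below $\lambda_0$, we use \eqref{second} and lose a factor $\lambda_0^{2N}\le\Theta$. Recall that $\nu^{-K}=\lambda^{-K/10}$, and sum over $\lambda$. With $N_1=N+K/10-\sigma$, we obtain
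\[
u=u'+u'',\qquad\|u'\|_{L^\infty H^{N_1}}+\|u''\|_{X^{N_1}}\lesssim\eps+\Theta\delta^2 .
\]

Let $|\alpha|\le N_1-\sigma$, and apply Leibniz' rule to $\p^\alpha\CC(u)$. In each term, replace the argument with the most derivatives by $u'+u''$. The other arguments are controlled by $\|u\|_{X^N}$. The bound \eqref{holder}, with $p=2$ for $u'$ and $p=6$ for $u''$, gives
\[
\|\p^\alpha\CC(u)\|_{L^{3/2}L^{6/5}+L^1L^2}\lesssim\delta^2(\eps+\Theta\delta^2).
\]
By \eqref{strich} and \eqref{first}, $\|w\|_{X^{N_1-\sigma}}\lesssim\eps+\Theta\delta^2$.

In the same way, $\p^\alpha\CB(u,u)$ is $O(\eps+\Theta\delta^2)$ in $(L^3\cap L^\infty)_t(L^{3/2}+L^3)_x$. By Sobolev embedding, $\CB(u,u)$ obeys the same bound as $w$. Since $N_1-\sigma\ge N+K/20$, Proposition~\ref{apriori} follows from \eqref{defw}. \qed

\section{Existence and uniqueness}\label{sec:exist}

\subsection*{Data of finite energy}
We use the local theory of \cite[Theorem 1.2]{ABZ}, in infinite depth, in the following form. Let $s>2$, let $(h_0,\psi_0)\in H^{s+2}\times H^{s+2}$, and suppose that the Taylor coefficient $a$ is at least $\frac12$. Then there is a unique solution in $C([0,T];H^{s+1/2}\times H^{s+1/2})$ whose velocity trace is in $C([0,T];H^s)$. The time $T$ is bounded below on bounded sets of such data. We take $s=N+1$.

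Suppose that $\widehat{u_0}\in C_c^\infty(\RR^2\setminus\{0\})$. Suppose also that the assumptions of Proposition~\ref{apriori} on $u_0$ and $\ell$ hold on $[0,T]$, with $\eps\le e^{-C(1+A^2)}$ and $C$ large. Take for $\delta$ a large multiple of $\eps$. A continuity argument shows that, as long as the solution exists within $[0,T]$,
\begin{equation}\label{unif}
\|u\|_{X^{N+K/20}}\lesssim\eps,\qquad\mbox{and hence}\qquad\|w(0)\|_{H^{N+3}}+\|\CC(u)\|_{L^1H^{N+3}}\lesssim\eps^2 .
\end{equation}
In particular $a=1+O(\eps)$. By Leibniz' rule and Lemma~\ref{nf},
\begin{equation}\label{BH}
\|\CB(u,u)\|_{H^k}\lesssim\|u\|_{W^{k+2,6}}\|u\|_{H^N},\qquad k\le N+3 .
\end{equation}
Insert this in \eqref{defw}, first with $k=N$ and then with $k=N+3$. We find that $u$ stays bounded in $H^{N+3}$. By the second equation of (WW), $\|\psi\|_2$ grows at most linearly. The solution therefore exists on all of $[0,T]$.

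\subsection*{General data}
Assume \eqref{hyp}. Since $\p_t\ell=-i\Lambda^{1/2}\ell$, Sobolev embedding in time gives $\|\ell\|_{X^{N+K}}\lesssim\eps$ on $[0,\infty)$.

Choose $u_0^n\to u_0$ in $W^{N+2K,4}$, with $\widehat{u_0^n}\in C^\infty_c(\RR^2\setminus\{0\})$. By Mikhlin's theorem, $e^{-it\Lambda^{1/2}}(1-\Delta)^{-1}$ is bounded on $L^4$, locally uniformly in $t$. So on each bounded interval $[0,T]$, the linear waves $\ell^n$ converge to $\ell$ in $X^{N+K}$ and in $\CM$. For $n$ large, the solution $u^n$ thus exists on $[0,T]$ and satisfies \eqref{unif}, with a constant independent of $n$ and $T$.

A subsequence converges to a function $u$, locally uniformly with $N$ derivatives. We can pass to the limit in each monomial of $\CN$. Indeed, Mikhlin multipliers are weakly continuous, and in each product one factor is finite dimensional and converges locally uniformly. The series converges uniformly in $n$, so $u$ solves (WW).

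The limit satisfies \eqref{unif} on $[0,\infty)$, together with \eqref{defw} and \eqref{eqw}. Hence $w\in C([0,\infty);H^{N+3})$, and $\CB(u,u)$ is continuous in $W^{N+3,3}$. Thus $u$ is continuous in $W^{N+2,4}$. By Lemma~\ref{nf}, $\CB(u,u)$ is then continuous in $H^N$, and so is $u-\ell$.

\subsection*{Uniqueness}
Let $u+U$ be another solution, with $U$ continuous in $H^N$ and $U(t_0)=0$. It suffices to show that $U=0$ for $t$ near $t_0$, where both solutions are small in $W^{N-1,6}$.

The function $U$ solves \eqref{linU} with $v$ replaced by $u$, and with $f=\CN(u+U)-\CN(u)-D\CN(u)U$. So \eqref{eqY} holds, without truncation; the identities leading to it extend by density to coefficients in $W^{N-1,6}$. By \eqref{holder}, Sobolev embedding and interpolation,
\[
\|g\|_2\lesssim\|U\|_{H^\sigma}^2\lesssim\|U\|_{H^{-1}}\|U\|_{H^{2\sigma+1}}\lesssim\|Y\|_2 .
\]
We differentiate $\la\sH Y,Y\ra\sim\|Y\|_2^2$ in time. The contribution of $\Lambda^{1/2}J\sH$ vanishes, and $\p_t\sH$ is bounded on $L^2$. The transport term in the first component is handled by integration by parts.

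For the second component, let $\theta=\Lambda^{-1/2}Y_2$, and let $\phi$ be its harmonic extension in the flattened domain. Taking $V\cdot\nabla_x\phi$ as test function in \eqref{dirichlet} and integrating by parts in $x$ gives
\[
|\la G(h)\theta,V\cdot\nabla\theta\ra|\lesssim\|\nabla_{x,z}\phi\|_2^2\lesssim\|Y_2\|_2^2 .
\]
Gronwall's lemma yields $Y=0$, hence $U=0$. The theorem is proved. \qed

\section{Scattering}\label{sec:scat}

We prove Corollary~\ref{scat}. By \eqref{eqw} and \eqref{unif}, $e^{it\Lambda^{1/2}}w(t)$ converges in $H^N$ to a limit $w_\infty$ of size $O(\eps^2)$.

The function $\|u(t)\|_{W^{N+2,6}}$ belongs to $L^3_t$ and is Lipschitz in $t$, so it tends to $0$. By Lemma~\ref{nf}, $\CB(u,u)\to0$ in $W^{N,3}$. The first assertion now follows from \eqref{defw}.

If $u_0\in H^N$, then $u(t)\in H^N$ for all $t$. By \eqref{defw} and \eqref{BH}, $u$ is bounded in $H^N$. Using \eqref{BH} once more, $\CB(u,u)\to0$ in $H^N$. \qed

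\section{Large data and data of infinite energy}\label{sec:data}

\subsection*{Proof of Corollary~\ref{large}}
Let $s=N+2K$ and $\eps_0=\|\ell\|_{L^3L^6}$. By Lemma~\ref{linear} and Sobolev embedding,
\[
\|\ell\|_\CM+\|\ell\|_{L^3W^{s+1,6}}+\|u_0\|_{W^{s+1,4}}\lesssim A .
\]
We also have $\|u_0\|_6\lesssim\|\ell\|_{L^3W^{1,6}}$ and $\|u_0\|_4\le\|u_0\|_2^{1/4}\|u_0\|_6^{3/4}$. By interpolation, $\eps\lesssim A\eps_0^\theta$ for some $\theta>0$ depending on $N$. So \eqref{hyp} holds, with $CA$ in place of $A$, if $C_N'$ is large. \qed

\medskip
For the example given in the introduction, $\|\ell\|_{L^3L^6}$ tends to $n^{-1/3}\|e^{-it\Lambda^{1/2}}\chi\|_{L^3L^6}$ as the points $x_j$ separate, by dominated convergence.

\subsection*{Proof of Corollary~\ref{random}}
The frequencies of $\ell$ lie in a fixed annulus. By Bernstein's inequality, it suffices to make
\[
\Xi=\|u_0\|_4+\|\ell\|_{L^3L^6}+\|\ell\|_{L^2L^{12}}
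\]
smaller than a constant depending on $\chi$ and $N$, and to take $A=1$.

Let $\chi_t=e^{-it\Lambda^{1/2}}\chi$. The dispersive estimate gives $\|\chi_t\|_{2r}\lesssim\la t\ra^{-1+1/r}$ for $r\ge1$. As $\chi_t$ has bounded frequencies, the same bound holds for its $l^{2r}$ norm on any translate of $\mathbb Z^2$. Let $p\ge q$. Young's inequality with $1+\frac2p=\frac2q+\frac1r$ yields
\[
\Big\|\Big(\sum_j|c_j|^2|\chi_t(x-j)|^2\Big)^{1/2}\Big\|_{L^p_x}\lesssim\|c\|_{l^q}\la t\ra^{\frac2p-\frac2q}.
\]
Since $q<3$, the right side is in $L^3_t$ for $p=6$, and in $L^2_t$ for $p=12$. We also use it with $p=4$ and $t=0$.

By the inequalities of Minkowski and Khintchine, $(\mathbb E\,\Xi^k)^{1/k}\lesssim\sqrt k\,\|c\|_{l^q}$ for all $k\ge12$. Chebyshev's inequality, optimized in $k$, gives the stated probability. \qed

\medskip
Finally, $\widehat{u_0}$ is the product of $\widehat\chi$ and of the periodic distribution $\sum g_jc_je^{-ij\cdot\xi}$. If $\widehat\chi$ does not vanish on a closed period cell, then $u_0\in L^2$ forces $c\in l^2$. This justifies the remark which follows Corollary~\ref{random}.

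\appendix

\section{Linear estimates}\label{ap:lin}

\begin{lemma}\label{linear}
We have $\|e^{-it\Lambda^{1/2}}f\|_{X^s}\lesssim\|f\|_{H^{s+1}}$ and, uniformly in $T$,
\begin{align}
\|w\|_{X^s}&\lesssim\|w(0)\|_{H^{s+2}}+\sum_{|\alpha|\le s+2}\|\p^\alpha\CL w\|_{L^1L^2+L^{3/2}L^{6/5}},\label{strich}\\
\|w\|_\CM&\lesssim\|w(0)\|_{H^{52}}+\|\CL w\|_{L^1H^{52}} .\label{slow}
\end{align}
\end{lemma}

\begin{proof}
Stationary phase gives $\|e^{-it\Lambda^{1/2}}P_\mu\|_{L^1\to L^\infty}\lesssim\mu^{3/2}|t|^{-1}$. For $\mu=1$, the Strichartz estimates \cite{KT} therefore hold with the admissible pairs $(\infty,2)$ and $(3,6)$. After rescaling, each use of the pair $(3,6)$ costs $\mu^{1/2}$. Passing from $L^2$ to $L^6$ costs $\mu^{2/3}$. Summing over $\mu$ gives the first two assertions.

By Minkowski's inequality, it suffices to prove \eqref{slow} for linear waves. Let $\gamma\in\Gamma_\mu$, and consider the map $f\mapsto(e^{-it\Lambda^{1/2}}P_\mu f)(\gamma(t))$. Composed with its adjoint, it has a kernel of the form
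\[
k(t,s)=\int e^{i(\gamma(t)-\gamma(s))\cdot\xi-i(t-s)|\xi|^{1/2}}\,\widetilde\varphi(\xi/\mu)\,d\xi,
\]
with $\widetilde\varphi$ supported in $\frac12\le|\xi|\le2$. We always have $|k|\lesssim\mu^2$.

If $|t-s|\ge10^3\la\mu\ra^{3/2}$, then $|\gamma(t)-\gamma(s)|\le\frac15\mu^{-1/2}|t-s|$. The group velocity is at least $\frac13\mu^{-1/2}$, so the phase is not stationary and
\[
|k|\lesssim\mu^2(1+\mu^{1/2}|t-s|)^{-2}.
\]
By Schur's test, the map has norm $O(\mu^{3/4}\la\mu\ra)$ from $L^2_x$ to $L^2_t$. It remains to sum over $\mu$.
\end{proof}

\section{The Dirichlet--Neumann operator and multilinear estimates}\label{ap:multi}

\subsection*{A series for $G(h)$}
Flatten the fluid domain by a vertical translation, and let $\phi(x,z)$, $z<0$, be the potential in the new variables. For any extension $\widetilde\theta$ of a function $\theta$,
\begin{equation}\label{dirichlet}
\la G(h)\psi,\theta\ra=\iint_{z<0}(I+M)\nabla_{x,z}\phi\cdot\nabla_{x,z}\widetilde\theta,\qquad
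M=\begin{pmatrix}0&-\nabla h\\-\nabla h^T&|\nabla h|^2\end{pmatrix}.
\end{equation}
Let $\CH=L^2((-\infty,0);\mathbb C^3)$, and let $E(\xi)=|\xi|^{-1/2}e^{z|\xi|}(i\xi,|\xi|)$, which is a unit vector of $\CH$. For $\zeta\in H^1_0(-\infty,0)$, put $d_\xi\zeta=(i\xi\zeta,\zeta')$. Let $\Pi(\xi)=d_\xi(d_\xi^*d_\xi)^{-1}d_\xi^*$ be the orthogonal projection on the range of $d_\xi$.

Both $E$ and $\Pi$ are smooth for $\xi\ne0$, and a dilation of $\xi$ acts on them through a unitary dilation of $z$. Their derivatives of order $k$ are therefore $O(|\xi|^{-k})$ in norm. By the Hilbert space version of Mikhlin's theorem, they define multipliers which are bounded on $L^p$ for $1<p<\infty$.

We have $\Pi E=0$ and $\nabla_{x,z}\phi=E\Lambda^{1/2}\psi+\Pi\nabla_{x,z}\phi$. The equation for $\phi$ reads $\Pi(I+M)\nabla_{x,z}\phi=0$. Hence $\nabla_{x,z}\phi=(I+\Pi M)^{-1}E\Lambda^{1/2}\psi$ when $\|\nabla h\|_\infty$ is small. Taking $\widetilde\theta=e^{z\Lambda}\theta$ in \eqref{dirichlet}, we obtain
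\begin{equation}\label{DN}
G(h)=\Lambda^{1/2}\CG\Lambda^{1/2},\qquad\CG=I+\sum_{n\ge0}E^*M(-\Pi M)^nE .
\end{equation}
Each term of $\CG$ is symmetric. The series also converges on $L^6$, where it corresponds to the harmonic extension with gradient in $L^6_xL^2_z$.

\subsection*{Expansions}
A \emph{monomial} of degree $n$ is an expression which is $n$-linear over $\RR$, and is built from derivatives of order at most $\sigma$ of its arguments. The allowed operations are products, conjugation, convolution with finite measures, and Mikhlin multipliers, possibly operator valued. We require that there be at most $\sigma$ \emph{marked} arguments, such that each Mikhlin multiplier acts on an expression containing one of them.

The size of a monomial is the product of the norms of its measures and multipliers. An \emph{expansion} is a sum of monomials in which those of degree $n$ have total size at most $C^n$.

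By \eqref{DN}, $G(h)\psi$ is an expansion in $u$, whose marked argument is $\Lambda^{1/2}\psi=\Im u$. To see this, write the outer $\Lambda^{1/2}$ as a Mikhlin multiplier composed with $1-\Delta$, and use Leibniz' rule. Expanding $(1+|\nabla h|^2)^{-1}$, we see that $\CN$, $B$ and $V$ are expansions. The class is stable under a fixed number of products, differentiations, and substitutions of an expansion for one argument.

\begin{lemma}\label{multi}
Let $\mathcal T$ be a monomial of size $1$ and degree $n\ge2$. Let $p\in\{2,6\}$ and $\frac1r=\frac1p+\frac16\min(n-1,2)$. For each $j$,
\begin{equation}\label{holder}
\|\mathcal T(f_1,\dots,f_n)\|_r\le C^n\|f_j\|_{W^{\sigma,p}}\prod_{i\ne j}\|f_i\|_{W^{\sigma,6}} .
\end{equation}
Consequently, the quantity
\[
C^nn^s\sum_j\|f_j\|_{X^s}\prod_{i\ne j}\|f_i\|_{X^{s/2+\sigma}}
\]
bounds $\mathcal T(f_1,\dots,f_n)$ in $(L^{3/2}\cap L^\infty)W^{s-\sigma,3}$ if $n=2$, and in $(L^1\cap L^\infty)H^{s-\sigma}$ if $n\ge3$.
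\end{lemma}

\begin{proof}
Choose a set $I$ of indices different from $j$, containing all the marked ones other than $j$, with $\min(n-1,2)\le|I|\le\sigma+2$. Put the arguments indexed by $I$ in $L^q$, where $|I|/q=\frac16\min(n-1,2)$. Put $f_j$ in $L^p$, and the remaining arguments in $L^\infty$. This is possible because $q\ge6$, so that $W^{1,6}$ embeds in both $L^q$ and $L^\infty$.

Each Mikhlin multiplier then acts on a Lebesgue space with exponent between $\frac65$ and $3(\sigma+2)$. So \eqref{holder} follows from H\"older's inequality, with $C$ independent of $n$. For the second assertion, use Leibniz' rule, take $p=6$, and let $f_j$ be the argument with the most derivatives.
\end{proof}

In particular, for $s\ge4\sigma$, an expansion maps a small ball of $X^s$ into $X^{s-\sigma}$. On a ball of radius $\delta$, its terms of degree at least $k\ge3$ contribute $O(2^{-k}\delta^3)$ in $L^1H^{s-\sigma}$.

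\section{A class of almost local operators}\label{ap:calc}

Fix $\kappa\ge1$ and a function $F\ge0$ on $\RR^2$ satisfying \eqref{Ftemp}. Let $\varsigma$ be the sum of Lebesgue measure and of the unit mass at the origin. We consider operators
\[
Zg(x)=\int z(x,y)\,g(x-y)\,d\varsigma(y),
\]
where $z$ may be matrix or operator valued. For $n\in\{0,1,2\}$ and $1\le j\le10$, we write $Z\in\CO_n^j$ if
\[
|\p_x^\alpha z(x,y)|\le F(x)^{n/2}\zeta(y)\quad\mbox{for $|\alpha|\le j$},\qquad\int\la\kappa y\ra^{10j}\zeta\,d\varsigma\lesssim1 .
\]

\begin{lemma}\label{calc}
(i) The class $\CO_0^j$ is a Banach algebra, which contains $\chi(D/\kappa)$ for $\chi\in C_c^\infty$. Moreover $\CO^j_{n+1}\subset\delta\CO_n^j$.

\smallskip
(ii) Let $Z\in\CO_n^j$, $Z'\in\CO_{n'}^j$ and $n''=\min(n+n',2)$. Then $Z^*\in\CO_n^{j-1}$ and $ZZ'\in\CO_{n''}^{j-1}$. If one of the two kernels is scalar, then $[Z,Z']\in\kappa^{-1}\CO_{n''}^{j-1}$.

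\smallskip
(iii) Let $l(\xi,\eta)$ be supported in $|\xi|\sim\kappa$, with $|\p_\xi^\alpha\p_\eta^\beta l|\lesssim\la\eta\ra^3\kappa^{-|\alpha|}|\eta|^{-|\beta|}$. If $f^\natural\lesssim F^{n/2}$, then the operator
\[
\operatorname{Op}(l,f)g=\iint e^{ix\cdot(\xi+\eta)}\,l(\xi,\eta)\widehat f(\eta)\widehat g(\xi)\,d\eta\,d\xi
\]
belongs to $\CO_n^{10}$.

\smallskip
(iv) Suppose that $|z(x,y)|\le W(x)\zeta(y)$, where $W(x)\lesssim\la\kappa y\ra^{10}W(x-y)$ and $\int\la\kappa y\ra^5\zeta\,d\varsigma\lesssim1$. Then $|\la Zg,g\ra|\lesssim\int W|g|^2$.
\end{lemma}

\begin{proof}
Up to translation by $y+y'$, the kernel of $ZZ'$ is a superposition of the products $z(x,y)z'(x-y,y')$. The kernel of $Z^*$ is $z(x-y,-y)^*$. This gives (i). It also gives the first two claims of (ii), since replacing $F(x-y)$ by $F(x)$ costs at most $\la\kappa y\ra^6$.

For the commutator, the kernel is a superposition of
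\[
z(x,y)\big[z'(x-y,y')-z'(x,y')\big]-z'(x,y')\big[z(x-y',y)-z(x,y)\big].
\]
Each difference costs one $x$ derivative and a factor $|y|\le\kappa^{-1}\la\kappa y\ra$, or the same with $y'$.

For (iii), localize $l$ to $|\eta|\sim\mu$ and integrate by parts. For $|\alpha|\le10$ and any $k$, the contribution of $P_\mu f$ to $\p_x^\alpha z(x,y)$ is bounded by
\[
C_k\,\kappa^2\la\kappa y\ra^{-k}\la\mu\ra^{15}(\rho_\mu*|P_\mu f|)(x).
\]
We then sum over $\mu$ and use \eqref{major}.

Finally, (iv) follows from $W(x)\lesssim\la\kappa y\ra^5W(x)^{1/2}W(x-y)^{1/2}$ and the Cauchy--Schwarz inequality.
\end{proof}

In Section~\ref{sec:energy}, the basic operators belong to classes with $j=10$, and (ii) is applied at most seven times in succession. All the operators there thus have $j\ge3$, and the index $j$ is omitted.

\end{document}
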